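\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemp}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ep}{\epsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\adj}{\operatorname{adj}}
\title{Compact $G_2$-Manifolds from Semi-Flat Coassociative Fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We show that every solution of the semi-flat $G_2$ equation on a compact $3$-manifold, with nodal singularities along a link, is the collapsed limit of compact $G_2$-manifolds fibred by $4$-tori. The fibres are coassociative outside an exponentially thin neighbourhood of the discriminant. We construct such solutions on $S^3$ from pairs of rational elliptic surfaces. This gives a mirror pair of compact manifolds of holonomy $G_2$ with dual torus fibrations, for which the limiting semi-flat metrics also have holonomy $G_2$. One of the pair is simply connected with $b^2=0$ and $b^3=5$.
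\end{abstract}

\section{Introduction}
Strominger, Yau and Zaslow \cite{syz} proposed that mirror Calabi-Yau manifolds carry dual special Lagrangian torus fibrations. In the metric form of their conjecture the fibres shrink, and away from the discriminant the Ricci-flat metric approaches a semi-flat one. Gross and Wilson \cite{gw} proved this for K3 surfaces by gluing the metric of Ooguri and Vafa \cite{ov} into a semi-flat metric. In higher dimensions, results such as that of Li \cite{li} produce the fibration on a set of nearly full volume.\\

For $G_2$-manifolds the corresponding conjecture, with coassociative $4$-tori as fibres, is due to Acharya \cite{ach}, Gukov, Yau and Zaslow \cite{gyz} and Lee and Leung \cite{ll}. Baraglia \cite{bar} settled the local theory of the limit: semi-flat $G_2$-manifolds correspond to positive minimal $3$-folds in $\R^{3,3}$. Donaldson \cite{don} found the same equation for K3 fibres, and Englebert \cite{eng} has constructed compact coassociative K3 fibrations. For torus fibres the evidence comes from flat orbifolds \cite{ach} and from conjectural fibrations of twisted connected sums \cite{bdz}. We know of no earlier case in which a semi-flat metric of holonomy $G_2$ is shown to arise from compact $G_2$-manifolds. This requires global solutions of Baraglia's equation and a way of passing from them to smooth metrics. We provide both.\\

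The key result is Theorem \ref{main}, a $G_2$ version of the theorem of Gross and Wilson. Suppose we have a solution on a compact $3$-manifold $B$ with nodal singularities along a link. Then there is a compact $7$-manifold, fibred over $B$ by tori of size $\ep$, with torsion-free $G_2$-structures which converge to the semi-flat one as $\ep\to0$. All fibres further than $e^{-c/\ep}$ from the discriminant are coassociative. There is no obstruction and no genericity hypothesis. We do not prove that the remaining fibres can be made coassociative for the torsion-free structure, and the work of Joyce \cite{joyce2} on special Lagrangian fibrations gives reason for doubt. We do show that all fibres, including the singular ones, are coassociative for a closed $G_2$-structure exponentially close to it.\\

In Theorem \ref{exist} we construct solutions on $S^3$. The approximate solution is built from two rational elliptic surfaces, in the manner of Kovalev's twisted connected sum \cite{kov} and its adiabatic version in \cite{don}. We twist by torsion sections, much as finite groups are used in \cite{gnz}. The difficulty is to perturb a solution which is singular along a link. For K3 fibres this is a free boundary problem, whose linear model already needs the Nash-Moser theorem \cite{don2}. For torus fibres we find that moving the $3$-fold along a null plane of $\R^{3,3}$ keeps the link fixed. The equation is then quadratic in the divergence-free matrix of Madsen and Swann \cite{ms}, and can be solved by a contraction.\\

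The dual tori give a second compact $G_2$-manifold with the same limit. In Theorem \ref{example} we work out one such mirror pair. Both manifolds have holonomy $G_2$, and so do the semi-flat metrics. In particular the limit is not described by the Monge-Amp\`ere equation. Both manifolds have $b^2=0$ and $b^3=5$, and we know of no earlier example of holonomy $G_2$ with $b^2+b^3$ so small.

\section{Semi-flat fibrations with nodal singularities}\label{secnodal}
Let $B$ be a compact connected $3$-manifold, $L\subset B$ a link and $B_0=B\setminus L$. Let $\Lambda$ be a local system on $B_0$ with fibre $\Z^4$ and monodromy in ${\rm SL}(4,\Z)$. Write $\Lambda_\R=\Lambda\otimes\R$ and let $vol$ be the volume form on its fibres. The flat bundle $H=\wedge^2\Lambda_\R^*$ has an inner product of signature $(3,3)$ given by $\beta\wedge\beta=2\langle\beta,\beta\rangle vol$.

A closed $H$-valued $1$-form $\xi$ is locally $du$ for a map $u$ to $\R^{3,3}$. We call $\xi$ {\em positive} if $h=\langle\xi,\xi\rangle$ is a Riemannian metric, and {\em minimal} if also $d*_h\xi=0$. By \cite[Theorem 5.1]{bar}, if $\xi$ is minimal then
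\begin{equation}\label{sf}
\phi=dvol_h+\xi,\qquad \psi=vol+*_h\xi
\end{equation}
are the $3$-form and $4$-form of a torsion-free $G_2$-structure on the total space of $\Lambda_\R$. Here $B_0$ is oriented so that $\phi$ is a positive $3$-form. For each $\ep>0$ this structure descends to the torus bundle $\Lambda_\R/\ep\Lambda$, whose fibres are flat and coassociative.\\

Take fibre coordinates with $vol=dw_1\,dw_2\,ds\,d\mu$, omitting wedge signs, and write
\begin{equation}\label{coords}
u=x_1\,dw_1ds+x_2\,dw_2ds+x_3\,dw_1dw_2-y_1\,dw_2d\mu+y_2\,dw_1d\mu+y_3\,ds\,d\mu .
\end{equation}
Then $\langle u,u\rangle=\sum x_iy_i$. Put $z=x_1+ix_2=re^{i\vartheta}$. A {\em product solution} is a graph
\begin{equation}\label{product}
y_1+iy_2=Y(z),\qquad y_3=x_3=t,
\end{equation}
where $Y$ is holomorphic, $dY/dz=V+iU$ and $V>0$. It is minimal, with $h=V|dz|^2+dt^2$. With $\theta=ds+Ud\mu$ the forms (\ref{sf}) are
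\begin{equation}\label{gh}
\begin{aligned}
\phi&=dt\,dw_1dw_2-dt\,\omega_0-dw_1\,\omega_1-dw_2\,\omega_2,\\
\psi&=\tfrac12\omega_1^2-dw_1dw_2\,\omega_0-dw_2dt\,\omega_1-dt\,dw_1\,\omega_2,
\end{aligned}
\end{equation}
where $\omega_0,\omega_1,\omega_2$ is the Gibbons-Hawking triple
\begin{equation*}
\omega_0=d\mu\,\theta+Vdx_1dx_2,\quad \omega_1=dx_1\theta+Vdx_2d\mu,\quad \omega_2=dx_2\theta+Vd\mu\,dx_1.
\end{equation*}
Let $\xi_{n,c}$ be the product solution with $dY/dz=c-\frac{n}{2\pi}\log z$, where $n>0$ and $c\in\R$. It is single valued for the local system with monodromy $s\mapsto s+n\mu$ about $z=0$.

We say that a form is $O(r^\alpha)$ if its coefficients in the coordinates $x_1,x_2,t,w,s,\mu$, and all their derivatives with respect to $r\partial_r,\partial_\vartheta,\partial_t$, are bounded by multiples of $r^\alpha$ for $(\vartheta,t)$ in compact sets.

\begin{defn}\label{nodal}
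A {\em nodal semi-flat structure} on $B$ is a triple $(L,\Lambda,\xi)$, with $\xi$ minimal, such that near each component of $L$ there are
\begin{itemize}
\item tubular coordinates $(z,t)$, with $t$ periodic, and integral fibre coordinates in which the monodromy about the meridian is $s\mapsto s+n\mu$, $n\ge1$,
\item smooth maps $c:\R\to\R$ and $\gamma:\R\to{\rm SL}(4,\R)$, with $\gamma$ commuting with this monodromy,
\end{itemize}
for which $\gamma(t)^*\xi_{n,c(t)}$ is well defined on the punctured tube and
\begin{equation*}
\xi=\gamma(t)^*\xi_{n,c(t)}+O(r^\alpha)\quad\text{for some }\alpha\in(\tfrac12,1).
\end{equation*}
We call $n$ the {\em multiplicity} of the component.
\end{defn}

Near $L$ the metric $h$ is comparable to $|\log r||dz|^2+dt^2$, so the completion of $(B_0,h)$ is homeomorphic to $B$. We denote it by $(B,h)$.

\begin{rem}\label{real}
It is enough to check the definition in real unimodular fibre coordinates, with any real $n>0$. Indeed, rescaling $s$ and $\mu$ inversely, and $z$ accordingly, multiplies $n$ by any positive number we wish. Two unimodular coordinate systems with the same $n$ differ by a matrix which can be absorbed in $\gamma$.
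\end{rem}

\begin{prop}\label{dual}
Identify $\wedge^2\Lambda_\R^*$ with $\wedge^2\Lambda_\R$ using $vol$. If $(L,\Lambda,\xi)$ is a nodal semi-flat structure then so is $(L,\Lambda^*,\xi)$. It has the same metric $h$ and the same multiplicities, and its fibres are the dual flat tori.
\begin{proof}
The identification is a flat isometry, so it preserves $h$ and minimality. It takes the self-dual forms of a unimodular metric to those of the dual metric. On the dual fibre choose coordinates with $(dw_1',dw_2',ds',d\mu')=(-\partial_{w_2},\partial_{w_1},\partial_\mu,-\partial_s)$. Then (\ref{coords}) goes to the same expression with $x_3$ and $y_3$ exchanged. Hence $\xi_{n,c}$ goes to $\xi_{n,c}$, while $\gamma$ is replaced by its inverse transpose.
\end{proof}
\end{prop}

\section{Construction of compact $G_2$-manifolds}\label{secglue}
Fix a nodal semi-flat structure. We will fill in the singular fibres, extend $\phi$ and $\psi$ over them as closed forms and remove the torsion.\\

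We recall the Ooguri-Vafa space \cite{ov,gw}. Let $V_1$ be the harmonic function on $\C\times\R/\Z$ with poles $1/(4\pi\,{\rm dist})$ at the $n$ points $(z,\mu)=(0,(j+\frac12)/n)$, such that $V_1+\frac n{2\pi}\log r$ decays like $e^{-2\pi r}$. Take a circle bundle with connection $\theta_1$ such that $d\theta_1=*dV_1$, and add a point over each pole. This gives a smooth $4$-manifold $N$ with a circle action, on which the forms $\omega_i$ are smooth and closed. It retracts onto the fibre $z=0$, a cycle $I_n$ of $n$ spheres.

Since $V_1$ is even in $\mu$, there is a horizontal section over $\mu=0$. After adding a constant multiple of $d\mu$ to $\theta_1$, there is a fibre coordinate $s$ over $z\ne0$, zero on this section, for which $\theta_1-ds+\frac n{2\pi}\vartheta\,d\mu$ decays exponentially. The map $(s,\mu)\mapsto(-s,-\mu)$ extends smoothly to $N$. Now scale $z,s,\mu,\theta_1$ by $\ep$, call the resulting connection $\theta_\ep$, and put
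\begin{equation*}
V_\ep=V_1(z/\ep,\mu/\ep)-\tfrac n{2\pi}\log\ep,\qquad V_0=-\tfrac n{2\pi}\log r,\qquad\theta_0=ds-\tfrac n{2\pi}\vartheta\,d\mu.
\end{equation*}
Thus $(V_\ep,\theta_\ep)-(V_0,\theta_0)$ decays exponentially in $r/\ep$.

A matrix in ${\rm SL}(4,\R)$ commuting with $s\mapsto s+n\mu$ acts by
\begin{equation*}
d\mu\mapsto a\,d\mu,\qquad dw\mapsto A\,dw+b\,d\mu,\qquad ds\mapsto a(ds+\kappa),\qquad a^2\det A=1,
\end{equation*}
where $\kappa$ is a linear combination of $dw_1,dw_2,d\mu$. An integral matrix of this kind extends to $N\times T^2$, by means of the circle action and the involution. This applies to the monodromy along a component of $L$. We may therefore complete $\Lambda_\R/\ep\Lambda$ over each component by a bundle over the circle with fibre $N\times T^2$. The result is a compact manifold $X$, independent of $\ep$ up to diffeomorphism, and a map $\pi:X\to B$ with singular fibres $I_n\times T^2$. The zero section and the involution $-1$ extend to $X$. Over the tubes the translations in $(w_1,w_2,s)$ give a local $T^3$-action.\\

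Replacing $\gamma$ by $-\gamma$ if necessary we have $a>0$. We take $z/a(t)$ as a new tubular coordinate, still called $z$. For $\tau\in\R$ and $\ep\ge0$ let $\phi^\tau_\ep,\psi^\tau_\ep$ be obtained from (\ref{gh}) by the substitution
\begin{equation}\label{subs}
(dx,d\mu,\theta,dw,V)\mapsto(a\,dx,\;a\,d\mu,\;a(\theta_\ep+\kappa),\;A\,dw+b\,d\mu,\;V_\ep+\lambda),
\end{equation}
where $\lambda=c-\frac n{2\pi}\log a$ and all parameters are evaluated at $\tau$. These forms are closed and are defined for all $z\in\C$ (with $z\neq0$ if $\ep=0$). Where $V_\ep+\lambda>0$ they are a $G_2$-structure and its $4$-form. Let $\hat\phi_\ep,\hat\psi_\ep$ be the forms which equal $\phi_\ep^\tau,\psi_\ep^\tau$ at the points where $t=\tau$. They are well defined on the tube because $\gamma^*\xi_{n,c}$ is. Decreasing $\alpha$ slightly to absorb logarithms, Definition \ref{nodal} gives
\begin{equation}\label{approx}
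\phi-\hat\phi_0=O(r^\alpha),\qquad\psi-\hat\psi_0=O(r^\alpha).
\end{equation}

Put $R=\ep|\log\ep|^2$. For estimates on the tubes we fix an invariant metric on $N$ equal to $|dz|^2+d\mu^2+\theta_1^2$ outside a compact set, scale it by $\ep^2$ and add $|dw|^2+dt^2$, with $t$ in a bounded interval. We say that a tensor is $\tO(\ep^\beta)$ if for each $k$ its $k$th derivative is bounded by $\ep^{\beta-k}|\log\ep|^{C_k}$. On $r\le3R$ the function $V_\ep+\lambda$ is bounded below by a positive multiple of $|\log\ep|$. Hence $\hat\phi_\ep$, its metric and the inverse metric are $\tO(1)$ there. The same is true of $\phi$ on $r\ge R$.

\begin{lemp}\label{closed}
There are closed forms $\tilde\phi,\tilde\psi$ on $X$, equal to $\phi,\psi$ outside the tubes $r\le2R$, such that $\tilde\phi-\hat\phi_\ep$ and $\tilde\psi-\hat\psi_\ep$ are $\tO(\ep^\alpha)$ on $r\le3R$. They are invariant under $-1$ and the local $T^3$-action.
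\begin{proof}
First we find primitives $\eta_j$ of $\omega_j$ for $j=1,2$. For $\ep=0$ take
\begin{equation*}
\eta_1=x_1\theta_0+(V_0+\tfrac n{2\pi})x_2\,d\mu,\qquad\eta_2=x_2\theta_0-(V_0+\tfrac n{2\pi})x_1\,d\mu.
\end{equation*}
For $\ep=1$ the form $\omega_j$ vanishes on the central fibre, so has a primitive on $N$. On $r\ge1$ this differs from the form above by an exponentially decaying form and a closed form. The first cohomology of this region is spanned by $d\mu$ and $d\vartheta$. The class $d\vartheta$ does not occur, by Stokes' theorem on the zero section, where $\omega_j$ vanishes. So the closed form extends to $N$ and can be subtracted. Scaling, and adding multiples of $(\log\ep)\,x_kd\mu$, we get smooth primitives for each $\ep>0$. They are $\tO(\ep)$ on $r\le3R$ and approach those for $\ep=0$ exponentially in $r/\ep$.

Let $\Xi$ stand for $\phi$ or $\psi$, and let $\Xi_\ep^\tau|$ denote the restriction of $\Xi_\ep^\tau$ to a slice $N\times T^2$. Then $d\hat\Xi_\ep=dt\wedge\partial_\tau\Xi^\tau_\ep|$ at $\tau=t$. Under (\ref{subs}) the forms $\omega_0,\omega_1,\omega_2$ become $a^2$ times
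\begin{equation*}
\omega_0+d\mu\,\kappa+\lambda\,dx_1dx_2,\quad\omega_1+dx_1\kappa+\lambda\,dx_2d\mu,\quad\omega_2+dx_2\kappa+\lambda\,d\mu\,dx_1.
\end{equation*}
Expand (\ref{gh}), using $a^2\det A=1$ and $d\mu\,\omega_0=dx_1\omega_1$. There is a term $-dw_1dw_2\,\omega_0$ in $\psi_\ep^\tau|$ which does not depend on $\tau$. The rest of $\Xi_\ep^\tau|$ is a linear combination of forms
\begin{equation*}
\omega_j\wedge\beta,\qquad dx_j\wedge\beta,\qquad\omega_1\wedge\omega_1\qquad(j=1,2),
\end{equation*}
where $\beta$ is a monomial in $dx,dw,d\mu$. The coefficients are smooth in $\tau$ and independent of $\ep$. These forms have primitives $\eta_j\wedge\beta$, $x_j\beta$ and $\eta_1\wedge\omega_1$. So locally in $\tau$ there are primitives $E_\ep$ of $\partial_\tau\Xi_\ep^\tau|$ such that $E_0$ is translation invariant and $O(r^\alpha)$, $E_\ep=\tO(\ep)$ on $r\le3R$, and $E_\ep-E_0$ decays exponentially in $r/\ep$. These conditions survive a partition of unity in $\tau$. We obtain closed forms $\Xi'_\ep=\hat\Xi_\ep+dt\wedge E_\ep$ along the whole component.

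By (\ref{approx}) the closed form $\Xi-\Xi_0'$ is $O(r^\alpha)$. Integrating radially from $r=0$ gives it a primitive $\beta_1=O(r^{1+\alpha})$. Integrating radially from infinity gives a primitive $\beta_2$ of $\Xi_0'-\Xi_\ep'$, which on $r\ge R$ is smaller than any power of $\ep$. Let $\chi$ be a cut-off function of $r/R$, equal to $0$ for $r\le R$ and $1$ for $r\ge2R$. Then
\begin{equation*}
\tilde\Xi=\Xi_\ep'+d(\chi(\beta_1+\beta_2))
\end{equation*}
equals $\Xi$ for $r\ge2R$ and satisfies the estimate. Finally we average over $T^3$ and $-1$, which fix $\Xi$ and $\hat\Xi_\ep$.
\end{proof}
\end{lemp}

We use Joyce's existence theorem \cite[Theorem 11.6.1]{joyce} in the form given in \cite[\S2.3]{jk}. Fix $\delta>0$ and let $l$ be small, depending only on $\delta$. Let $\tilde\phi$ be a closed $G_2$-structure on a compact manifold with injectivity radius at least $l$ and curvature at most $l^{-2}$. Suppose $\tilde\psi$ is closed and $\rho=\tilde\phi-*\tilde\psi$ satisfies
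\begin{equation*}
\|\rho\|_{C^0}\le l^\delta,\qquad\|\rho\|_{L^2}\le l^{7/2+\delta},\qquad\|d^*\rho\|_{L^{14}}\le l^{-1/2+\delta}.
\end{equation*}
Then $\tilde\phi+\sigma$ is torsion-free for a smooth exact form $\sigma$ with $|\sigma|\le Cl^\delta$, where $C$ depends only on $\delta$. The form constructed in \cite[\S11.6, Theorem G2]{joyce} solves
\begin{equation}\label{joyceeq}
d\sigma=0,\qquad d^*\sigma=d^*(\rho+G(\sigma)).
\end{equation}
Here $G(\sigma)$ is a universal smooth pointwise function of $\tilde\phi,\rho,\sigma$ with $G(0)=0$ and $|\partial G/\partial\sigma|\le C(|\rho|+|\sigma|)$. The form $\sigma$ is the limit of a canonical iteration, so it inherits the symmetries of $(\tilde\phi,\tilde\psi)$.

\begin{prop}\label{tf}
Let $0<\delta<\alpha-\frac12$. For small $\ep$ there is a torsion-free $G_2$-structure $\phi_\ep=\tilde\phi+\sigma$ on $X$, invariant under $-1$, where $\sigma=\tO(\ep^\delta)$ is exact and solves (\ref{joyceeq}).
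\begin{proof}
The metric of $\tilde\phi$ and its inverse are $\tO(1)$, so the bounds on curvature and injectivity radius hold with $l=\ep|\log\ep|^{-C}$. By Lemma \ref{closed}, $\rho=\tO(\ep^\alpha)$. It is supported in $r\le2R$, which has volume $\ep^6$ up to logarithms. Up to logarithms the three norms are therefore at most $\ep^\alpha$, $\ep^{3+\alpha}$ and $\ep^{\alpha-4/7}$, and Joyce's theorem applies. Since $\rho$ and $\sigma$ are small, (\ref{joyceeq}) is a small perturbation of an equation for $d+d^*$. Interior estimates on balls of radius $l$ now bound the derivatives of $\sigma$.
\end{proof}
\end{prop}

\section{The coassociative fibration}\label{secfib}
We will show that $\phi_\ep$ retains the local torus symmetries of $\tilde\phi$ to a much higher accuracy than Proposition \ref{tf} suggests, and use this to find the fibres. Call a tensor {\em exponentially small} if it and each of its derivatives is $O(e^{-c/\ep})$ for some $c>0$. Fix a small $r_0$, extend $r$ by $r_0$ outside the tubes $r<r_0$, and measure distances in $B$ with a fixed smooth metric. Let $P_3$ denote the average over $T^3$ on $r<r_0$, and $P_4$ the average over all fibre translations on $r>r_0/8$.

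\begin{lemp}\label{sym}
The form $\sigma-P_3\sigma$ is exponentially small on $r\le3r_0/4$, and $\sigma-P_4\sigma$ is exponentially small on $r\ge r_0/4$.
\begin{proof}
Let $P$ be either average and put $\sigma'=\sigma-P\sigma$. The torus preserves $\tilde\phi$ and $\rho$, so (\ref{joyceeq}) gives
\begin{equation*}
d^*\sigma'=d^*G',\qquad G'=(1-P)(G(\sigma)-G(P\sigma)).
\end{equation*}
On any invariant set $\|G'\|_{L^2}\le C\ep^\delta\|\sigma'\|_{L^2}$. Work over a small ball in $B$ and split $\sigma'$ into Fourier modes $\sigma_k$, which are closed. The torus has periods $\ep$, and its coordinate vector fields have bounded length. So for each $k\neq 0$ there is a generator $Z_k$ of length at most $C\ep$ with $\mathcal L_{Z_k}\sigma_k=i\sigma_k$. Then $\beta=-i\sum\iota_{Z_k}\sigma_k$ satisfies $d\beta=\sigma'$, and $\|\beta\|_{L^2}\le C\ep\|\sigma'\|_{L^2}$ on any invariant set.

Let $\chi$ be a cut-off function on $B$. From $\int\langle\sigma'-G',d(\chi^2\beta)\rangle=0$ we obtain
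\begin{equation*}
\int\chi^2|\sigma'|^2\le C\ep\sup|d\chi|\int_{{\rm supp}\,\chi}|\sigma'|^2.
\end{equation*}
Thus the integral of $|\sigma'|^2$ over a ball of radius $K\ep$ in $B$ is at most $C/K$ times that over the ball of radius $2K\ep$. The larger ball is covered by a fixed number of balls of radius $K\ep$. Take $K$ large and iterate a number of times proportional to $1/\ep$. This gives exponential smallness in $L^2$. Interpolation with the bounds of Proposition \ref{tf} completes the proof.
\end{proof}
\end{lemp}

The next proof uses the description of $T^3$-invariant coassociative submanifolds as level sets of multi-moment maps \cite{ms,at}.

\begin{prop}\label{exactfib}
There are a closed $G_2$-structure $\bar\phi$ exponentially close to $\phi_\ep$ and a smooth map $\bar\pi:X\to B$ all of whose fibres are coassociative for $\bar\phi$. The fibres are smooth tori, except over a link $L_\ep$ where they are homeomorphic to $I_n\times T^2$. The links $L_\ep$ are isotopic to $L$ and converge to it. Both $\bar\phi$ and $\bar\pi$ are invariant under $-1$, and the zero section is a section of $\bar\pi$.
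\begin{proof}
On $r_0/4\le r\le3r_0/4$ the form $P_3\sigma-P_4\sigma$ is exact and exponentially small. After rescaling the fibres this region is a fixed compact manifold, so there is an exponentially small primitive, which we average over $T^3$ and $-1$. Cutting it off gives a closed form $\bar\phi$, equal to $\tilde\phi+P_3\sigma$ for $r\le r_0/3$ and to $\tilde\phi+P_4\sigma$ for $r\ge r_0/2$, and $T^3$-invariant on the tubes.

The form $\tilde\phi$ vanishes on the singular fibres of $\pi$ and on those with $r\ge2R$. Hence $\phi_\ep$ and $\bar\phi$ are exact over small balls in $B$, and over the part of a tube where $t$ lies in an interval. For $r\ge r_0/2$ the restriction of $\bar\phi$ to a fibre is exact and translation invariant, so is zero. There we put $\bar\pi=\pi$.

On a tube, over a short interval in $t$, choose a $T^3$-invariant primitive of $\bar\phi$. Evaluating it on pairs of generators gives invariant functions $\nu=(\nu_1,\nu_2,\nu_3)$ with
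\begin{equation*}
d\nu_j=\bar\phi(\partial_{w_j},\partial_s,\cdot\,)\quad(j=1,2),\qquad d\nu_3=\bar\phi(\partial_{w_1},\partial_{w_2},\cdot\,).
\end{equation*}
The functions $\nu_1,\nu_2$ vanish on the zero set of $\partial_s$. Elsewhere the generators span a $3$-plane on which $\bar\phi$ vanishes. Such a plane lies in a unique coassociative $4$-plane, whose normal space is spanned by the cross products of the generators. So there $\nu$ is a submersion with coassociative fibres.

If we replace $\bar\phi$ by $\hat\phi_\ep$, the three $1$-forms become $J(t)(dx_1,dx_2,dt)$, where $J$ is block triangular with diagonal blocks $a^2A^T$ and $\det A$. The error $d\nu-J(t)(dx,dt)$ is $\tO(\ep^\delta)$, apart from a form on the base of size $O(r^\alpha)$ in $r\ge R$. The error is also small in the Euclidean metric on the orbit space with coordinates $(x,t,\mu)$. This needs checking only near a fixed point in $N$, at distance $d\le\ep$ say. There the derivative of the quotient map $N\to\R^3$ has singular values comparable to $d/\ep$. An invariant $1$-form on $N$ vanishes at the fixed point, so the bound on its derivative supplies the same factor $d/\ep$.

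It follows that $(x,t,\mu)\mapsto(\nu,\mu)$ is a small Lipschitz perturbation of a linear isomorphism. Each level set of $\nu$ is therefore the preimage of a graph over the $\mu$-circle, and meets the zero section once. Let $\bar\pi$ send it to the corresponding point of $B$. This is smooth, is independent of the choices and agrees with $\pi$ for $r\ge r_0/2$. The level sets with $\nu_1=\nu_2=0$ pass through all $n$ poles, and the others through none. They have the stated topology, and $L_\ep=\{\nu_1=\nu_2=0\}$ is a graph over $L$ which tends to $L$.
\end{proof}
\end{prop}

\begin{thm}\label{main}
Let $(L,\Lambda,\xi)$ be a nodal semi-flat structure on a compact $3$-manifold $B$. There is $c>0$ such that for all small $\ep$ the compact manifold $X$ has a torsion-free $G_2$-structure $\phi_\ep$ and a smooth map $\pi_\ep:X\to B$ with the following properties.
\begin{enumerate}
\item The map $\pi_\ep$ is a $T^4$-bundle away from $L_\ep$, has singular fibres $I_n\times T^2$ over $L_\ep$, and has an associative section.
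\item Every fibre at distance at least $e^{-c/\ep}$ from $L_\ep$ is coassociative for $\phi_\ep$. All fibres are coassociative for a closed $G_2$-structure within $e^{-c/\ep}$ of $\phi_\ep$.
\item As $\ep\to0$, $(X,\phi_\ep)$ converges to $(B,h)$ in the Gromov-Hausdorff sense. Over compact subsets of $B_0$ the curvature is bounded, and the lift of $\phi_\ep$ to $\Lambda_\R$ converges smoothly to the semi-flat form (\ref{sf}).
\end{enumerate}
The holonomy of $\phi_\ep$ is $G_2$ if and only if $\pi_1(X)$ is finite.
\begin{proof}
Let $b\in B$ have distance $d_b>0$ from $L_\ep$ and let $C_b=\bar\pi^{-1}(b)$. Call a bound polynomial if it is a fixed power of $1/(\ep d_b)$. Near $b$ the bundle $\bar\pi$ has a trivialisation in which $\bar\phi$, its metric and the inverse metric have polynomial bounds in each $C^k$. On a tube we may use $\nu,w,\mu$ and the circle coordinate given by parallel transport from the zero section around the $\mu$-circles, with the holonomy distributed linearly.

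Identify normal vector fields on $C_b$ with maps $f:C_b\to T_bB=\R^3$. We solve $(\exp f)^*\phi_\ep=0$, an equation with values in exact $3$-forms. For $\bar\phi$ in place of $\phi_\ep$, $f=0$ is a solution and the linearisation is $f\mapsto d(\sum f_i\alpha_i)$, where the $\alpha_i$ are closed and frame the self-dual $2$-forms \cite{mclean}. As $b^2_+(T^4)=3$ its kernel consists of the constants. Any exact $3$-form has a primitive with a polynomial $L^2$ bound, by comparison with a fixed flat torus. If $*d\beta$ is the coexact part of this primitive, then $*d\beta+d\beta$ is a self-dual primitive whose norm is larger by at most a factor $\sqrt2$. With elliptic estimates, the linearisation on maps of mean zero thus has an inverse $H^k\to H^{k+1}$ with a polynomial bound. The nonlinear terms also have polynomial bounds.

Now $\phi_\ep-\bar\phi$ is exponentially small. So if $c$ is small and $d_b\ge\frac12e^{-c/\ep}$, the implicit function theorem gives a unique small solution $f_b$ of mean zero. It is smooth in $b$, and its $C^1$ norm in all variables is $O(e^{-c'/\ep})$, with $c'/c$ as large as we please. Cut off these vector fields where $d_b\le e^{-c/\ep}$ and exponentiate. We get a diffeomorphism $\Psi$ of $X$ which commutes with $-1$. Then $\pi_\ep=\bar\pi\circ\Psi^{-1}$ and $\Psi_*\bar\phi$ satisfy (2). The zero section is a component of the fixed set of $-1$. Hence it is preserved by $\Psi$, and is associative by \cite[Proposition 10.8.1]{joyce}. This proves (1).

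Over a compact subset of $B_0$ the lift of $\sigma$ to $\Lambda_\R$ solves (\ref{joyceeq}) for the fixed structure $\phi$, with $\rho=0$. It tends to zero uniformly, hence smoothly. For the Gromov-Hausdorff limit we may use $\tilde\phi$. Outside $r\le2R$ the map $\pi$ is a Riemannian submersion whose fibres shrink, so in the limit distances in $X$ are at most those in $B$. Conversely, cut a shortest path in $X$ into pieces of a small fixed length. A piece which meets $r\le2R$ stays near $L$, where $|dt|$ is close to $1$ in both metrics. The slices of $r\le2R$ shrink, so between its first and last visits the piece is almost as long as the corresponding path along $L$. This proves (3). The last statement is \cite[Proposition 10.2.2]{joyce}.
\end{proof}
\end{thm}

\section{Approximate solutions from elliptic surfaces}\label{secapprox}
We turn to the existence of nodal semi-flat structures. Let $\Lambda_0$ be a lattice of covolume $1$ in oriented Euclidean $\R^4$. Let $P$ be a plane such that $P$ and $P^\perp$ are spanned by lattice vectors. Up to sign it determines unit self-dual and anti-self-dual forms
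\begin{equation*}
p=vol_P+vol_{P^\perp},\qquad q=vol_P-vol_{P^\perp}.
\end{equation*}
The orthogonal projection of $\Lambda_0$ to $P$ gives a finite subgroup $G_P$ of the elliptic curve $P/(P\cap\Lambda_0)$.

\begin{defn}
We call $P$ {\em admissible} if this curve is a fibre of a rational elliptic surface with section, all of whose singular fibres have type $I_k$, in such a way that the points of $G_P$ extend to torsion sections. Admissible planes $P_+,P_-$ form a {\em matching pair} if $\langle p_+,p_-\rangle=0$ and $q_+\ne\pm q_-$.
\end{defn}

Let $P$ be admissible and let $S\to\mathbb{CP}^1$ be the surface, with the given fibre over $\infty$. Let the monodromy of $S$ act on $\R^4$ through $P$, fixing $P^\perp$. It fixes $G_P$, so it moves each point of $\Lambda_0$ by an element of $P\cap\Lambda_0$. We get a local system $\Lambda$ on $\C\times\R/2\pi\Z$, away from one circle for each singular fibre. It is trivial near infinity.

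There is a meromorphic $2$-form on $S$ with no zeros and a simple pole along the fibre at infinity. Integration over cycles in the fibres turns it into a holomorphic $1$-form $\Omega$ with values in $P^*\otimes\C$. For orthonormal coordinates $w_1,w_2$ on $P^\perp$ put
\begin{equation*}
\xi_P=p\,dt+dw_1\wedge{\rm Re}\,\Omega+dw_2\wedge{\rm Im}\,\Omega.
\end{equation*}
Locally $\Omega=dz\otimes ds-i\,dY\otimes d\mu$, where $s,\mu$ are unimodular coordinates on $P$. We orient $P$ so that $(\partial_s,-\partial_\mu)$ is positive for the complex structure. Then $V>0$, and $\xi_P$ is the product solution (\ref{product}). Near a singular fibre take $\partial_s$ along the vanishing cycle. By Kodaira's description of the periods, $z$ is then a local coordinate and $dY/dz+\frac n{2\pi}\log z$ is holomorphic for some $n>0$.

Write the coordinate on $\C$ as $e^{\varrho+i\varphi}$. As $\varrho\to\infty$ we have $\xi_P=\xi_\infty+d(O(e^{-\varrho}))$. The constant form $\xi_\infty$ is an isomorphism onto $\wedge^2_+$. It sends $\partial_t$ to $p$ and maps the $(\varrho,\varphi)$-plane conformally to the orthogonal complement of $p$. Multiplying $\Omega$ by a constant, we can make $\xi_\infty(\partial_\varrho)$ any unit vector in this complement.\\

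Given a matching pair, complete $p_+,p_-$ to an orthonormal basis of $\wedge^2_+$ by $p_0$, and arrange that $\xi_\infty(\partial_{\varrho_\pm})=\pm p_0$. The forms $\xi_\infty$ identify the ends of our two solid tori with opposite ends of the cylinder $\wedge^2_+/(2\pi\Z p_++2\pi\Z p_-)$. Glue them with $\varrho_++\varrho_-=2T$. This exchanges meridian and longitude, so the result is $S^3$. Cut off the terms $O(e^{-\varrho_\pm})$ in the band $|\varrho_+-T|\le1$. We have shown the following.

\begin{prop}
A matching pair determines a link $L\subset S^3$, a local system $\Lambda$ and, for large $T$, closed positive forms $\xi_T$. Outside the band they equal $\xi_{P_\pm}$. On the band their mean curvature is $O(e^{-T})$ with all derivatives.
\end{prop}

\section{Solving the minimal submanifold equation}\label{secsolve}
We look for a minimal form $\xi_T+dv$. In this section $C$ denotes constants independent of $T$, and $a,b\in\{1,2\}$. Near each component of $L$ we use the coordinates (\ref{product}) and the discs $D_j=\{r<jr_0\}$. We take $r_0$ so small that on $D_5$ the function $V\ge1$ is comparable to $|\log r|$.

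The image of $\xi_T$ and its orthogonal complement are the tangent and normal bundles. Changing the sign of the inner product on the latter gives a norm on $H$. Let $E\subset H$ be a complement to the tangent bundle which is the null plane $\{x_1=x_2=x_3=0\}$ over $D_4$, is the normal bundle outside $D_5$, and is independent of $t$ over $D_5$. We take $v$ to be a section of $E$.

If $dv$ is small, $E$ is still transverse to the image of $\xi_T+dv$. So this form is minimal if and only if the volume is stationary under compactly supported sections $v'$ of $E$. Expanding twice the first variation in $v$, the condition becomes
\begin{equation}\label{weak}
Q(v,v')=\int(F_0+R(v))(v').
\end{equation}
Here $Q$ is $-2$ times the second variation at $\xi_T$. The terms $F_0$ and $R(v)$ are {\em sources}, by which we mean density-valued linear functions of the $1$-jet of $v'$. The source $F_0=O(e^{-T})$ is the mean curvature term. The source $R(v)$ is a smooth function of $dv$ which vanishes to second order.

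\begin{lemp}\label{coercive}
For large $T$ and $v$ compactly supported in $B_0$,
\begin{equation*}
\int(|v|^2+|dv|^2)\,dvol_h\le CT^C\,Q(v,v).
\end{equation*}
\begin{proof}
Let $v^\perp$ be the normal part of $v$ and $\Pi$ the second fundamental form. The normal bundle is negative definite, and $v$ is normal wherever $\xi_T$ is not minimal. So the second variation formula gives
\begin{equation*}
Q(v,v)\ge2Q_0-Ce^{-2T}\|v^\perp\|^2_{L^2},\qquad Q_0=\int|\nabla^\perp v^\perp|^2+|\langle\Pi,v^\perp\rangle|^2.
\end{equation*}
Near $L$ we have $(1+|\Pi|^2)dvol_h\le C(r\log r)^{-2}dx\,dt$. Hardy's inequality $\int f^2(r\log r)^{-2}dx\le4\int|\nabla f|^2dx$ holds for $f$ supported in the unit disc. Applied to a cut-off of $|v^\perp|$, it bounds $\int(1+|\Pi|^2)|v^\perp|^2$ near $L$ by $Q_0$ and the $L^2$ norm of $v^\perp$ away from $L$. Near $L$ the bundle $E$ is flat and null. Hence $|v|=\sqrt2|v^\perp|$ and $|dv|=\sqrt2|(dv)^\perp|\le C(|\nabla^\perp v^\perp|+|\Pi||v|)$. Elsewhere the geometry is uniformly bounded. It is therefore enough to bound $\|v^\perp\|_{L^2}^2$ by $CT^CQ_0$ away from $L$.

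On each half, the normal bundle is the parallel sum of $\R q_\pm$ and the normal bundle of the holomorphic curve $(z,Y(z))$. On the second summand $|\langle\Pi,v^\perp\rangle|^2=\frac12|\Pi|^2|v^\perp|^2$, and $\Pi$ is not identically zero. The Poincar\'e inequality, applied to the length of this component, bounds $v^\perp$ modulo $\R q_\pm$ on that half. On $|\varrho_+-T|\le2$ we have $dv^\perp=\nabla^\perp v^\perp+O(e^{-T})|v^\perp|$, so we can bound the difference between $v^\perp$ and its mean. As $q_+$ and $q_-$ are independent, we can also bound the mean. A last application of the Poincar\'e inequality, to $|v^\perp|$, gives the result.
\end{proof}
\end{lemp}

Over $D_4$ the section $v=(v_1,v_2,v_3)$ is a variation of $y$. The induced metric in the coordinates $x_1,x_2,x_3=t$ is exactly $g=g_0+e$, where $g_0={\rm diag}(V,V,1)$ and $e_{ij}=\frac12(\partial_iv_j+\partial_jv_i)$. The minimal submanifold equation is
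\begin{equation*}
\partial_iW^{ij}=0,\qquad W=\sqrt{\det g}\;g^{-1}.
\end{equation*}
Note that $g=\adj W$, the adjugate, which is quadratic in $W$. We have $W=W_0+\mathcal Ae+R(v)$, where $W_0={\rm diag}(1,1,V)$, $\mathcal A$ is linear and a symmetric matrix $F$ is identified with the source $F^{ij}\partial_iv_j'\,dx\,dt$. As $\mathcal A$ is inverse to the derivative of $\adj$ at $W_0$, we find
\begin{equation}\label{quad}
R(v)=-\mathcal A\adj(\mathcal Ae+R(v)).
\end{equation}
For a symmetric matrix put $F^\circ=\frac12(F^{11}-F^{22})+iF^{12}$ and $F^{tr}=\frac12(F^{11}+F^{22})$. If $\zeta=v_1+iv_2$ then $e^\circ=\db\zeta$ and $e^{tr}={\rm Re}\,\partial\zeta$, and
\begin{equation}\label{lin}
\begin{aligned}
(\mathcal Ae)^\circ&=-V^{-1}e^\circ,&(\mathcal Ae)^{tr}&=\tfrac12e_{33},\\
(\mathcal Ae)^{a3}&=-e_{a3},&(\mathcal Ae)^{33}&=e^{tr}-\tfrac12Ve_{33}.
\end{aligned}
\end{equation}
The pointwise norms satisfy
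\begin{equation}\label{norms}
\begin{aligned}
|dv|&\asymp V^{-1}|\partial_av_b|+V^{-1/2}(|\partial_tv_a|+|\partial_av_3|)+|\partial_tv_3|,\\
|F|&\asymp|F^{ab}|+V^{-1/2}|F^{a3}|+V^{-1}|F^{33}|.
\end{aligned}
\end{equation}

We now define the function spaces. Fix finitely many vector fields $Z_i$ on $S^3$, bounded with all derivatives, which span the tangent space outside the tubes over $D_1$, all uniformly in $T$. We take them to be independent of $t$ over $D_5$, with one equal to $\partial_t$ there and the others zero near $L$. Let $\|\cdot\|_Z$ be the sum of the $L^2$ norms of all derivatives of order at most $10$ along these fields. Integration by parts gives the usual Gagliardo-Nirenberg inequalities
\begin{equation}\label{gn}
\|Z_{i_1}\cdots Z_{i_j}f\|_{L^{20/j}}\le CT^C(\sup|f|)^{1-j/10}\|f\|_Z^{j/10}.
\end{equation}
So the norm $\sup|f|+\|f\|_Z$ satisfies the usual estimates for products and smooth compositions.

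Let $\mathcal C=C^{3/4}(D_2)$. Let $\mathcal B$ be the space of functions on $D_2\setminus0$ with finite norm
\begin{equation*}
\sup_{r\ge r_0}|f|+\sup_{l\le r_0}l^{3/4}[f]_{C^{3/4}(l\le r\le2l)}.
\end{equation*}
Functions in $\mathcal B$ are bounded by a multiple of $V$. We have $V\in\mathcal B$ and $\mathcal C\cdot\mathcal B\subset\mathcal B$. Let $\mathcal X$ be the Banach space of sources which are given by symmetric matrices over $D_3$ and have finite norm
\begin{equation*}
\|F\|=\|F\|_Z+\sup_t\left(\|VF^\circ\|_{\mathcal B}+\|F^{33}\|_{\mathcal B}+\|F^{tr}\|_{\mathcal C}+\|F^{a3}\|_{\mathcal C}\right),
\end{equation*}
summed over the components of $L$. By (\ref{norms}) and the Sobolev embedding outside $D_1$, this norm bounds $\sup|F|$.

\begin{prop}\label{linear}
For $F\in\mathcal X$ let $v$ be the solution of $Q(v,v')=\int F(v')$ given by Lemma \ref{coercive}, and put $\dot W=\mathcal Ae+F$. Then $\|v\|_Z$, $\|dv\|_Z$ and $\sup|dv|$ are at most $CT^C\|F\|$. Uniformly in $t$, the same bound holds for
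\begin{equation}\label{strong}
\dot W^{ab},\ \dot W^{a3},\ \partial_tv_j,\ \partial_av_3\ \text{ in }\mathcal C,\qquad\dot W^{33},\ \partial_av_b\ \text{ in }\mathcal B.
\end{equation}
\begin{proof}
The coefficients of $Q$ are invariant under the $Z_i$ near $L$ and are smoothly bounded elsewhere. Difference quotients along the $Z_i$ and Lemma \ref{coercive} therefore bound $\|v\|_Z$ and $\|dv\|_Z$. In particular $F$ and $dv$ are bounded in $C^4$ outside $D_1$, so we may cut off freely there.

By a logarithmic cut-off we may use test functions $v'_j$ which are smooth across $z=0$. So $\partial_i\dot W^{ij}=0$ holds in distributions over all of $D_3$. By (\ref{lin}) this reads
\begin{equation}\label{planar}
\begin{aligned}
2\partial\dot W^\circ&=-2\db F^{tr}+\tfrac12\partial_t^2\zeta-\partial_t(F^{13}+iF^{23}),\\
4\partial\db v_3&=2\partial_aF^{a3}-V\partial_t^2v_3+2\partial_tF^{33},\\
\db\zeta&=VF^\circ-V\dot W^\circ,
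\end{aligned}
\end{equation}
the last line being the definition of $\dot W^\circ$. We treat these as equations on each disc $t=$ constant. Recall that $V$ lies in every $L^p$, $p<\infty$. By (\ref{gn}) and the Sobolev embedding in $t$, we have bounds on each disc for $\partial_tF^{ij}$ in $L^9$ and $\partial_t^2F^{ij}$ in $L^2$. The bounds on $\|v\|_Z$ and $\|dv\|_Z$ control $\partial_t^kv_j$, $k\le3$, on each disc in $W^{1,p}$ for all $p<2$, hence in every $L^p$, $p<\infty$.

Differentiate (\ref{planar}) once in $t$. The $L^p$ estimates for the Cauchy and Beurling transforms bound $\partial_t\dot W^\circ$ and $\partial_a\partial_tv_3$ in $L^9$, and then $\partial_a\partial_t\zeta$ in $L^8$. Since $W^{1,8}\subset C^{3/4}$, this bounds $\partial_tv_j$ in $\mathcal C$. Now return to (\ref{planar}). The first two right hand sides are sums of a derivative of a function in $\mathcal C$ and a function in $L^8$. This bounds $\dot W^\circ$ and $\partial_av_3$ in $\mathcal C$, and then $\db\zeta$ in $\mathcal B$.

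It remains to bound $\partial\zeta$ in $\mathcal B$. For this we show that the Beurling transform is bounded on functions $f\in\mathcal B$ cut off near the boundary of $D_2$. Fix a small $l$. The transform of the characteristic function of $D_2$ vanishes in $D_2$, so we may subtract from $f$ its value at $z=l$. Then $|f|\le C\|f\|_{\mathcal B}(1+|\log(r/l)|)$. Split $f$ smoothly into a part supported in $l/4\le r\le8l$ and a part vanishing on $l/2\le r\le4l$. The first part is handled by the scale invariant H\"older estimate. On $l\le r\le2l$ the transform of the second has gradient at most $C\int|f|(l+r)^{-3}dx\le C\|f\|_{\mathcal B}/l$. This is the required bound. The remaining statements follow from (\ref{lin}) and (\ref{norms}).
\end{proof}
\end{prop}

\begin{prop}\label{nonlinear}
For large $T$, equation (\ref{weak}) has a solution $v$, smooth on $B_0$, with $\sup|dv|\le e^{-T/2}$. The functions (\ref{strong}), with $\dot W=W-W_0$, depend smoothly on $t$ as elements of $\mathcal C$ and $\mathcal B$.
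\begin{proof}
Let $\chi(z)$ equal $1$ on the discs $D_2$ and be supported in the discs $D_3$. For $F\in\mathcal X$ take $v$ and $\dot W$ from Proposition \ref{linear} and put
\begin{equation*}
\mathcal N(F)=F_0+(1-\chi)R(v)-\chi\,\mathcal A\adj\dot W.
\end{equation*}
The entry $\dot W^{33}$ occurs only in the entries $(\adj\dot W)_{ab}$, and there linearly. So these entries lie in $\mathcal B$ and the others in $\mathcal C$. By (\ref{lin}) this is just what is needed for the second part of the norm on $\mathcal X$. In orthonormal frames $\mathcal A\adj$ has constant coefficients, so (\ref{gn}) takes care of $\|\cdot\|_Z$. Thus $\mathcal N$ is smooth near $0\in\mathcal X$, and
\begin{equation*}
\|\mathcal N(0)\|\le Ce^{-T},\qquad\|\mathcal N(F)-\mathcal N(F')\|\le CT^C(\|F\|+\|F'\|)\|F-F'\|.
\end{equation*}
So $\mathcal N$ is a contraction on a ball of radius $T^{-C'}$ for some $C'$, and has a fixed point with $\|F\|\le Ce^{-T}$. Over $D_3$, subtracting (\ref{quad}) gives the pointwise bound
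\begin{equation*}
|F-R(v)|\le C(|dv|+|F|)\,|F-R(v)|.
\end{equation*}
Hence $F=F_0+R(v)$ everywhere, which is (\ref{weak}).

For smoothness in $t$, let $\chi_1(z)$ equal $1$ on $D_3$ and be supported in $D_4$. Put $v_\tau(z,t)=v(z,t+\tau\chi_1(z))$. This solves (\ref{weak}) with $R$ replaced by a function $R_\tau$, smooth in $\tau$, which differs from $R_0=R$ only over $D_4\setminus D_3$. The corresponding maps $\mathcal N_\tau$ form a smooth family of contractions on the same ball. For small $\tau$ the source $F_0+R_\tau(v_\tau)$ lies in this ball and is fixed by $\mathcal N_\tau$. It therefore depends smoothly on $\tau$, and by Proposition \ref{linear} so do the functions (\ref{strong}) for $v_\tau$. Over $D_2$ these are the translates of the functions for $v$. In particular $dv$ is locally H\"older on $B_0$, and $v$ is smooth by elliptic regularity.
\end{proof}
\end{prop}

\begin{thm}\label{exist}
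For every matching pair and all large $T$, the form $\xi=\xi_T+dv$ is a nodal semi-flat structure on $S^3$.
\begin{proof}
We check Definition \ref{nodal} using Remark \ref{real}. From now on $T$ is fixed. Completing the square in $g=\adj W$ gives
\begin{equation*}
h=g_{33}\left(dt+g_{33}^{-1}g_{a3}dx_a\right)^2+(\det W)\,m_{ab}\,dx_adx_b,
\end{equation*}
where $m$ is the inverse of the $2\times2$ matrix $W^{ab}$. Here $\det W\in\mathcal B$ and the other coefficients lie in $\mathcal C$. Fix $t_0$ and introduce linear coordinates $x'$ by evaluating these other coefficients at $(0,t_0)$. Namely, $dx_3'=\sqrt{g_{33}}(dt+g_{33}^{-1}g_{a3}dx_a)$ and $(x_1',x_2')=M(x_1,x_2)$, where $M$ is the positive multiple of $m^{1/2}$ with determinant $1$. On the disc $t=t_0$ we then have
\begin{equation}\label{hform}
h=f|dz'|^2+dx_3'^2+k,
\end{equation}
where $f\in\mathcal B$, and $k$ is of class $C^{2/3}$ and vanishes at the origin.

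Define $y'$ by $\sum x_i'y_i'=\sum x_iy_i$ and put $Y'=y_1'+iy_2'$. As $\det M=1$, the monodromy is still $Y'\mapsto Y'-inz'$. Restrict $h=\sum dx_i'dy_i'$ to the disc and take the trace-free part. Since $dy_3'$ has coefficients in $\mathcal C$, (\ref{hform}) shows that $\partial Y'/\partial\bar z'\in C^{2/3}$. The function $Y'+\frac n{2\pi}z'\log z'$ is single valued with gradient bounded by $C|\log r|$, so it is of class $C^{1,2/3}$. Together with $\partial_ty_j,\partial_ay_3\in\mathcal C$, this shows that on the disc
\begin{equation*}
\partial y'/\partial x'=\left(-\tfrac n{2\pi}\log z'\right)\oplus0+K+\text{an error at most }Cr^{2/3}.
\end{equation*}
Here the logarithm acts as a real $2\times2$ matrix and $K$ is constant. By (\ref{hform}) the symmetric part of $K$ is ${\rm diag}(c,c,1)$ for some $c$. We remove the skew part $K^-$ by replacing $y'$ with $y'-K^-x'$.

The change from $(x,y)$ to $(x',y')$ lies in the identity component ${\rm SL}(4,\R)/\pm1$ of ${\rm SO}(3,3)$, and commutes with the monodromy. So does a lift to ${\rm SL}(4,\R)$, because the monodromy is unipotent. These data are smooth and periodic in $t_0$. For $x'$ this follows from Proposition \ref{nonlinear}. The matrix $K$ is the limit, at the rate $r^{2/3}$, of functions of $t_0$ all of whose derivatives grow at most like $|\log r|$. By interpolation the convergence is smooth.

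Now let $t_0$ vary. Take $z'=M(t)(x_1,x_2)$ and $t'=\int\sqrt{g_{33}}\,dt+g_{33}^{-1/2}g_{a3}x_a$ as tubular coordinates, with coefficients evaluated at $(0,t)$. Their differentials agree with $dx'$ up to $O(r)$. So for smooth $\gamma$ and $c$ the coefficients of $\xi-\gamma(t')^*\xi_{n,c(t')}$ are at most $Cr^{2/3}$.

Finally we estimate derivatives. By Proposition \ref{nonlinear} all $t$-derivatives of $\xi$ grow at most like $|\log r|$. Consider a box of size $r/2$ in $x$ and $r\sqrt V$ in $t$ at distance $r$ from $L$. After an isometry and a dilation of $\R^{3,3}$, our $3$-fold over this box is a uniformly positive minimal graph with a uniform $C^{1,3/4}$ bound. Schauder estimates then bound all derivatives of $\xi$ with respect to $r\partial_r,\partial_\vartheta$ by powers of $|\log r|$. Mixed derivatives are bounded by pure ones of higher order. Interpolation now gives $\xi-\gamma^*\xi_{n,c}=O(r^\alpha)$ for every $\alpha<2/3$.
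\end{proof}
\end{thm}

\section{Mirror pairs}\label{secmirror}
By Proposition \ref{dual} and Theorem \ref{main}, a nodal semi-flat structure gives two compact $G_2$-manifolds $X$ and $X^\vee$, which collapse along dual tori to the same space $(B,h)$. Shatashvili and Vafa \cite{sv} predict that mirror $G_2$-manifolds have the same value of $b^2+b^3$.

\begin{prop}\label{betti}
If all multiplicities are $1$ and both $X$ and $X^\vee$ have holonomy $G_2$, then $b^2(X)+b^3(X)=b^2(X^\vee)+b^3(X^\vee)$.
\begin{proof}
The cohomology of $I_1\times T^2$ is the invariant part of that of a nearby fibre. So the Leray spectral sequence has $E_2^{p,q}=H^p(B,j_*\wedge^q\Lambda_\R^*)$, where $j:B_0\to B$ is the inclusion. The involution $-1$ acts on it by $(-1)^q$, so $d_2=0$. Consider $d_3:E^{0,q}\to E^{3,q-2}$. It vanishes for $q=2$ because there is a section, and for $q=4$ because $\tilde\psi$ is non-zero on the fibres. Also $E^{0,3}(X)\cong E^{0,1}(X^\vee)=0$, since $b^1(X^\vee)=0$. So the sequence degenerates, and likewise for $X^\vee$. As $\wedge^q\Lambda_\R\cong\wedge^{4-q}\Lambda_\R^*$, the two manifolds have the same total Betti number, which is $2(1+b^2+b^3)$.
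\end{proof}
\end{prop}

We finish with an example. Let $\Gamma=2\Z+i\Z$. In $\C\oplus\C$, with the metric scaled to give covolume $1$, take
\begin{equation*}
\Lambda_0=\Gamma\oplus\Gamma,\qquad P_+=\R(2+i)\oplus\R2,\qquad P_-=\R i\oplus\R(2+i).
\end{equation*}
The vectors shown are bases of $P_\pm\cap\Lambda_0$, and together they form a basis of $\Lambda_0$. The projections of $i$ and $2$ to $\R(2+i)$ are $\frac15(2+i)$ and $\frac45(2+i)$, while those of $2+i$ to $\R$ and $i\R$ lie in $\Gamma$. So both groups $G_{P_\pm}$ are cyclic of order $5$. Every elliptic curve with a point of order $5$ is a fibre of the universal curve over $X_1(5)$. This is a rational elliptic surface with singular fibres $I_5,I_5,I_1,I_1$ \cite{beau}, so $P_\pm$ are admissible.

The plane $P_-$ is obtained from $P_+$ by rotating the two factors through $\theta_1=\frac\pi2-\theta_2$ and $\theta_2=\arg(2+i)$. In unitary coordinates with $P_+=\R^2$ we have $p_+={\rm Re}\,dz_1dz_2$ and $q_+={\rm Re}\,dz_1d\bar z_2$. So $p$ is rotated through $\theta_1+\theta_2=\frac\pi2$, and $q$ through $\theta_1-\theta_2\notin\pi\Z$. Hence $P_\pm$ is a matching pair.

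\begin{thm}\label{example}
There is a nodal semi-flat structure on $S^3$, singular along a link with eight components, whose monodromy is Zariski dense in ${\rm SL}(4,\R)$. Its semi-flat metric and the dual one have local holonomy $G_2$. The compact manifolds $X$ and $X^\vee$ have holonomy $G_2$ and satisfy the conclusions of Theorem \ref{main}. Both have $b^2=0$ and $b^3=5$, while $\pi_1(X)=0$ and $\pi_1(X^\vee)=\Z/4$.
\begin{proof}
Apply Theorem \ref{exist} to the pair above. The Lie algebra of the Zariski closure of the monodromy contains $\mathfrak{sl}(P_+)$ and $\mathfrak{sl}(P_-)$. A complex subspace invariant under $\mathfrak{sl}(P)$ contains $P$ or is orthogonal to it. Since $P_+$ and $P_-$ span $\R^4$ and are not orthogonal, the algebra is irreducible. It fixes no $2$-form, because $p_\pm,q_\pm$ are independent, and no non-degenerate quadratic form, because it contains elements of rank one. Every proper irreducible subalgebra of $\mathfrak{sl}_4$ lies in $\mathfrak{sp}_4$ or $\mathfrak{so}_4$, so the monodromy is Zariski dense.

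Suppose the local holonomy of the semi-flat metric is smaller than $G_2$. By Berger's list and analyticity, the space $\mathcal P$ of parallel vector fields on the universal cover of $\Lambda_\R$ is then non-zero. The group $\R^4\rtimes\pi_1(B_0)$ acts orthogonally on $\mathcal P$. The weights of $\R^4$ form a finite set preserved by the monodromy, so they are zero. Thus for $Z\in\mathcal P$ the closed forms $Z^\flat$ and $\iota_Z\phi$ are translation invariant. They restrict on the fibres to flat sections of $\Lambda_\R^*$ and $H$, not both zero unless $Z=0$. This gives a non-zero invariant subspace on which the monodromy is bounded. But both representations are irreducible and unbounded, a contradiction. The same argument applies to $\Lambda^*$.

Next we show that all multiplicities are $1$. At an $I_k$ fibre with vanishing cycle $e$, the monodromy moves $x\in\Lambda_0$ by $k({\rm pr}_Px\cdot e)e$. For $k=1$ the multiplicity is therefore $1$. For $k=5$ it is $1$ unless $G_P$ is generated by $e/5$. In that case the quotient of the surface by $G_P$ would have a fibre $I_{25}$. This is impossible, since the quotient is again a rational elliptic surface.

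By van Kampen's theorem and the zero section, $\pi_1(X)$ is the quotient of $\Lambda_0$ by the vanishing cycles. A rational elliptic surface is simply connected, so those on each half generate $P_\pm\cap\Lambda_0$. Hence $\pi_1(X)=0$. Applying this to the quotient surfaces, the vanishing cycles of $X^\vee$ generate the annihilators of $P_\pm^\perp$ in $\Lambda_0^*$. So $\pi_1(X^\vee)$ is dual to
\begin{equation*}
\Lambda_0/(P_+^\perp\cap\Lambda_0+P_-^\perp\cap\Lambda_0)=\Gamma/\langle-2+4i,2\rangle\oplus\Gamma/\langle i,-2+4i\rangle=\Z/4.
\end{equation*}
Both groups are finite, so both manifolds have holonomy $G_2$.

For the Betti numbers write $X=X_+\cup_{T^6}X_-$. Each half is the product of a circle with a fibration over a disc $\Sigma$. The sheaf $j_*P^*$ on $\mathbb{CP}^1$ has Euler characteristic $4-4=0$ and no $H^0$ or $H^2$, so it has no cohomology. Its cohomology on $\Sigma$ thus lies in degree one and restricts isomorphically to $H^1(\partial\Sigma,P^*)$. Now use the Leray spectral sequence over $\Sigma$, which is split by $-1$. It shows that $H^*(X_\pm)$ injects into $H^*(T^6)$. The image is the subspace fixed by the reflection $r_\pm$ which is $-1$ on $P_\pm$ and $\partial_{\varphi_\pm}$, and $+1$ on $P_\pm^\perp$ and $\partial_{t_\pm}$. By Mayer-Vietoris, $b^k(X)$ is the dimension of the constant $k$-forms even under both $r_\pm$, plus that of the constant $(k-1)$-forms odd under both.

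All these forms are fixed by the rotation $r_+r_-$. Its eigenvalues are $\lambda^{\pm1},-\lambda^{\pm1},-1,-1$, where $\lambda=(3+4i)/5$ is not a root of unity. It fixes no $1$-forms. The fixed $2$-forms are spanned by the area forms of the three planes of rotation, which are odd. The fixed $3$-forms have dimension $4$, and half of them are even because $r_+$ exchanges $\lambda$ and $\lambda^{-1}$. Hence $b^2=0$ and $b^3=2+3=5$. The real local system is the same for $X^\vee$ on each half, with the same planes $P_\pm$, so the calculation applies to it as well.
\end{proof}
\end{thm}

\end{document}
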